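\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand\M{{\mathcal M}}
\newcommand\N{{\mathcal N}}
\newcommand\G{{\mathcal G}}
\newcommand\K{{\mathcal K}}
\newcommand\OO{{\mathcal O}}
\newcommand\DD{{\mathcal D}}
\newcommand\CC{{\mathbb C}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\Ch{\mathrm{Ch}}
\newcommand\gr{\mathrm{gr}}

\begin{document}

\title{The discriminant criterion for minimal fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a projective morphism from a smooth complex variety $X$ onto an arbitrary variety $Z$, with $K_X$ relatively semiample. Take any Whitney stratification of $Z$ such that $f$ is smooth over the open stratum. We prove that, at every point of $X$, the image of $df$ contains the tangent space of the stratum below. Hence the homotopy type of the fibers is constant along the strata, and a crepant resolution of a Whitney equisingular family is a simultaneous resolution. We also prove that a log minimal normal crossing compactification of a smooth family is automatically toroidal, and we give an application to the Gieseker-Petri loci of pencils.
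\end{abstract}
\maketitle

\section*{Introduction}
Let $f:X\to Z$ be a projective surjective morphism of irreducible complex varieties, with $X$ smooth. Its \emph{discriminant} $\Delta$ is the complement of the largest smooth open subset of $Z$ over which $f$ is smooth. Many special loci in moduli spaces arise in this way. The example behind this paper is the Gieseker-Petri locus
$$
\widetilde{GP}^1_{g,d}=\{[C]\in\M_g\,\vert\,\ker\mu_{0,V}\neq0\textrm{ for some }(L,V)\in G^1_d(C)\},
$$
where $\mu_{0,V}:V\otimes H^0(C,K_C\otimes L^{-1})\to H^0(C,K_C)$ is multiplication. It is the discriminant of the universal family of pencils $\G^1_d\to\M_g$.

One would like to know how much of $f$ can be read off the pair $(Z,\Delta)$. The model is Zariski's criterion \cite{Z}, by which a family of plane curve singularities is equisingular as soon as the reduced discriminant of a projection is smooth over the parameter space. Nothing of this kind holds for an arbitrary $f$, since blowing up a point of $f^{-1}(\Delta)$ does not change $\Delta$. To stratify $f$ one must in general look inside all the singular fibers.

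We call $f$ \emph{minimal} if $K_X$ is $f$-semiample. This class contains the families of canonically polarized or Calabi-Yau varieties with smooth total space, Lagrangian fibrations, the Iitaka fibrations of smooth good minimal models, and projective crepant resolutions. For all of them the discriminant is enough:

\begin{thm}\label{thm:main}
Let $f:X\to Z$ be minimal, and take any Whitney stratification\footnote{Stratifications are finite, the strata are connected, smooth and algebraic, and the closure of a stratum is a union of strata.} of $Z$ such that $f$ is smooth over the open stratum. If $x\in X$ and $S$ is the stratum through $f(x)$, then
$$T_{f(x)}S\subset df_x(T_xX).$$
\end{thm}

No assumption is made on the singularities of $Z$ or of the fibers, and $f$ need not be flat. The first consequence is topological.

\begin{cor}\label{cor:top}
In the situation of Theorem \ref{thm:main}:
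\begin{enumerate}
\item the fibers of $f$ over the points of a stratum are homotopy equivalent;
\item for any local system $\mathbb L$ of abelian groups on $X$, the sheaves $R^if_*\mathbb L$ are locally constant on every stratum;
\item every support in the Decomposition Theorem for $Rf_*\QQ$ is the closure of a stratum.
\end{enumerate}
\end{cor}

When $f$ is birational, Theorem \ref{thm:main} applies to every Whitney stratification of $Z$, and we obtain:

\begin{cor}\label{cor:sim}
Let $p:Z\to T$ be a morphism to a smooth variety which is a submersion on each stratum of a Whitney stratification of $Z$. Let $f:X\to Z$ be a projective resolution with $K_X$ relatively nef, for instance a crepant one. Then $p\circ f$ is smooth, and $f$ restricts to a resolution of every reduced fiber of $p$.
\end{cor}

Our second theorem is a counterpart of Abhyankar's Lemma in any relative dimension.

\begin{thm}\label{thm:log}
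Let $f:X\to B$ be a projective surjective morphism of smooth varieties, and let $D\subset B$ and $E\supset f^{-1}(D)$ be reduced simple normal crossing divisors. Assume that $X$ and all the intersections of components of $E$ are smooth over $B\setminus D$. If $K_X+E$ is $f$-semiample, then
$$f^*\Omega^1_B(\log D)\longrightarrow\Omega^1_X(\log E)$$
is injective at every point. In other words, $f$ is log smooth, or toroidal.
\end{thm}

For example, if $D$ is smooth, then every stratum of $E$ lying over $D$ is smooth over $D$. Thus no further degeneration can occur along the boundary.

Earlier work on these questions mostly concerns the codimension of $\Delta$. Over a smooth base, $\Delta$ is a divisor for finite maps by Zariski-Nagata purity. The case of families of curves goes back to Dolgachev \cite{D}, Simha and Ramanujam, while Mumford found counterexamples in higher relative dimension (see the account in \cite{Kae}). For Gieseker-Petri loci, Bruno and Sernesi \cite{BS} proved that, if $\rho(g,r,d)\geq 0$, a component is a divisor when its general curve has no $g^{r+1}_d$. Lelli-Chiesa showed that the whole Gieseker-Petri locus is a divisor for $g\leq13$ \cite{LC1}, but not for $g=18$ \cite{LC2}. Theorem \ref{thm:main} describes instead what happens over the points of $\Delta$, in every codimension.

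Migliorini and Shende \cite{MS} bound the supports of $Rf_*\QQ$ by the higher discriminants of $f$, which are defined through $df$. Corollary \ref{cor:top} gives a bound which depends only on $(Z,\Delta)$. The relation between Whitney conditions and simultaneous resolution was studied by Teissier \cite{T1}. Laufer \cite{La} proved that, for isolated surface singularities in $\CC^3$, these conditions imply simultaneous resolution, in a sense stronger than ours. For symplectic resolutions the tangent vectors to the strata are lifted by Hamiltonian vector fields (cf. \cite{Kal}); this method is not available for a general Whitney stratum, along which the singularities of $Z$ may have moduli. For families of curves, Theorem \ref{thm:log} is related to the extension theorem of de Jong and Oort \cite{JO}.

The paper is organized as follows. In the first section we regard a root of a pluricanonical form as a section $u$ of the lowest piece of a Hodge module, and attach to it a cone $\Ch(u)$ in a cotangent bundle. The construction is taken from Popa and Schnell \cite{PS}, who build on Viehweg and Zuo \cite{VZ}; a logarithmic variant appears in \cite{W}. The covering needed to extract the root has new singular fibers, unrelated to $\Delta$, so the characteristic variety of the whole Hodge module is too large to be of use. The cone $\Ch(u)$ ignores these fibers, and it still records the critical points of $f$. The key step, Lemma \ref{lem:key}, bounds $\Ch(u)$ over a hypersurface in terms of its part over the complement. It is an analogue, for a single section, of Ginsburg's description of the characteristic variety of a localization \cite{Gi}.

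In the second and third sections we prove Theorems \ref{thm:main} and \ref{thm:log}, in a pointwise form that needs no global positivity. The last section returns to pencils. Here $\M_g$ denotes the smooth moduli stack, and $\mu_{1,V}:\ker\mu_{0,V}\to H^0(C,K_C^2)=T^*_{[C]}\M_g$ is the Gaussian map $\sum s_i\otimes r_i\mapsto\sum r_i\,ds_i$.

\begin{thm}\label{thm:petri}
Let $(g+2)/2\leq d\leq g-1$. Then $\widetilde{GP}^1_{g,d}$ has pure codimension $1$. If $[C]$ lies on a stratum $S$ of a Whitney stratification of this divisor, then the images of the maps $\mu_{1,V}$, for all $(L,V)\in G^1_d(C)$, are conormal to $S$. If $[C]$ is a smooth point of the divisor, then only finitely many pencils in $G^1_d(C)$ violate the Petri condition, and $\dim\ker\mu_{0,V}=1$ for each of them.
\end{thm}

For $d=g-2$, a finiteness statement under different hypotheses is the main step of \cite{LC1} in genus $12$ and $13$.

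\section{Some useful estimates}
In this section $B$ is a smooth quasi-projective variety. For a subset $\Lambda\subset T^*B$, we write $\Lambda_b$ for its fiber over $b\in B$. We use Saito's theory \cite{S1,S2}, with right $\DD$-modules.

Let $(\N,F)$ be the filtered $\DD_B$-module underlying a mixed Hodge module, with indices shifted so that $F_{-1}\N=0$. We view $\gr^F\N$ as a coherent sheaf on $T^*B$. A global section $u$ of $F_0\N$ is then a section of this sheaf, and we denote its support by
$$\Ch(u)\subset T^*B.$$
This is the closed cone defined by the annihilator of $u$ in $\mathrm{Sym}\,T_B$.

Suppose that $t,y_1,\ldots,y_k$ are \'etale coordinates on $B$, and let $V_\bullet\N$ be the Kashiwara-Malgrange filtration along $t=0$. It is increasing, exhaustive and discretely indexed by $\QQ$, and each $V_\alpha$ is stable under $\OO_B$ and the vector fields $\partial_{y_i}$. We need three of its properties:
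\begin{enumerate}
\item[(V1)] $(F_p\cap V_\alpha)\,t=F_p\cap V_{\alpha-1}$ for $\alpha<0$;
\item[(V2)] $(F_p\,\gr^V_\alpha\N)\,\partial_t=F_{p+1}\,\gr^V_{\alpha+1}\N$ for $\alpha>-1$;
\item[(V3)] the map $t:\gr^V_0\N\to\gr^V_{-1}\N$ is strict with respect to $F$.
\end{enumerate}
The first two belong to the definition of a Hodge module \cite[3.2.1]{S1}. The third holds because the map underlies the morphism $\mathrm{Var}$ of mixed Hodge modules.

\begin{lem}\label{lem:key}
Let $t$ be a function on $B$ whose differential vanishes nowhere, and assume that $t$ acts injectively on $\N$. Then $\Ch(u)$ is contained in the closure $\Gamma$ of the set
$$\{\eta+\tau\,dt(b)\,\vert\,t(b)\neq0,\ \eta\in\Ch(u)_b,\ \tau\in\CC\}.$$
\end{lem}
\begin{proof}
We may assume that $B$ is affine, with \'etale coordinates $t,y_1,\ldots,y_k$. By (V2) and the vanishing of $F_{-1}$, we have $F_0\,\gr^V_\beta\N=0$ for all $\beta>0$. Hence $u\in V_0$.

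Next we check that
\begin{equation}\label{eq:sat}
w\in V_0\ \textrm{ and }\ wt\in F_p\quad\Longrightarrow\quad w\in F_p.
\end{equation}
By (V3) there is $w'\in F_p\cap V_0$ such that $(w-w')t\in F_p\cap V_{\alpha-1}$ for some $\alpha<0$. By (V1) this element equals $w''t$ with $w''\in F_p$. As $t$ is injective, $w=w'+w''$, which proves (\ref{eq:sat}).

The cone $\Gamma$ is invariant under translation by multiples of $dt$. It is therefore defined by homogeneous polynomials in the symbols of $\partial_{y_1},\ldots,\partial_{y_k}$, with coefficients in $\OO_B$. Let $P$ be one of them. Since $tP$ vanishes on $\Ch(u)$, some power $(tP)^N$ annihilates $u$ in $\gr^F\N$. Let $e$ be the degree of $P^N$, and let $Q$ be a differential operator in the $\partial_{y_i}$ with symbol $P^N$. Then
$$uQ\in V_0,\qquad uQ\,t^N\in F_{e-1}.$$
Applying (\ref{eq:sat}) $N$ times, we get $uQ\in F_{e-1}$. Thus $P^N$ annihilates $u$ in $\gr^F\N$, and $P$ vanishes on $\Ch(u)$.
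\end{proof}

Now let $f:X\to B$ be a projective morphism, not necessarily surjective, from a smooth variety of dimension $n$. Let $E$ be a reduced simple normal crossing divisor on $X$, possibly zero. We say that $\eta\in T^*_bB$ is \emph{critical at} $x\in f^{-1}(b)$ if $f^*\eta$ is zero in the fiber of $\Omega^1_X(\log E)$ at $x$. When $E=0$, this means that $\eta$ annihilates $df_x(T_xX)$.

\begin{prop}\label{prop:root}
Let $\sigma$ be a nonzero section of $\omega_X(E)^{\otimes m}$, with $m\geq1$. There exist $(\N,F)$ and $u$ as above with the following properties.
\begin{enumerate}
\item Every covector in $\Ch(u)$ is critical at some point of $X$.
\item If $\sigma(x)\neq0$, every covector which is critical at $x$ lies in $\Ch(u)$.
\item A function $t$ on an open subset of $B$ acts injectively on $\N$ if the zero set of $t\circ f$ is contained in $E$. When $E=0$, it is enough that $t\circ f$ is not identically zero.
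\end{enumerate}
\end{prop}
\begin{proof}
Consider the variety of $m$-th roots of $\sigma$ in the total space of $\omega_X(E)$, and choose one of its irreducible components. It is finite and surjective over $X$, and \'etale where $\sigma\neq0$. Take a projective resolution $Y$ of it, which is an isomorphism where $\sigma\neq0$, and such that the reduced preimage $G\subset Y$ of $E$ has simple normal crossings. Let $\pi:Y\to X$ be the projection and $h:=f\circ\pi$. The root of $\sigma$ is a section $\ell$ of $\pi^*\omega_X(E)$. We define
$$u\in H^0(Y,\omega_Y(G))$$
as the image of $\ell$ under the pull-back of logarithmic forms. It does not vanish at any point $y$ with $\sigma(\pi(y))\neq0$.

Let $\N:=\mathcal H^0h_+\,\omega_Y(*G)$, with its Hodge filtration. To describe its associated graded sheaf, set $\hat Y:=Y\times_BT^*B$ and let $\hat h:\hat Y\to T^*B$ be the projection. The rule $(y,\eta)\mapsto h^*\eta$ defines a section $\theta$ of the pull-back of $\Omega^1_Y(\log G)$ to $\hat Y$. Omitting pull-backs from the notation, we consider its Koszul complex
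$$\K:=\big[\OO\stackrel{\theta}{\longrightarrow}\Omega^1_Y(\log G)\stackrel{\theta}{\longrightarrow}\cdots\stackrel{\theta}{\longrightarrow}\omega_Y(G)\big],$$
placed in degrees $-n,\ldots,0$. The logarithmic de Rham complex $\Omega^{n+\bullet}_Y(\log G)\otimes\DD_Y$ is a filtered resolution of $\omega_Y(*G)$ (cf. \cite[Prop. 3.1]{MP}). So the filtered direct image is $Rh_*(\Omega^{n+\bullet}_Y(\log G)\otimes h^*\DD_B)$, whose associated graded complex is $R\hat h_*\K$. By Saito's theorem \cite[Thm. 2.14]{S2}, this direct image is strict and its cohomology modules underlie mixed Hodge modules. With our normalization of the indices, it follows that
$$\gr^F\N\simeq R^0\hat h_*\K,\qquad F_{-1}\N=0,\qquad F_0\N=h_*\omega_Y(G).$$
In particular $u$ is a section of $F_0\N$, and its class in $R^0\hat h_*\K$ is obtained by viewing $u$ as a section of the last term of $\K$.

(1) The section $\theta$ is the image of a section $\theta'$ of $\pi^*\Omega^1_X(\log E)$, which vanishes at $(y,\eta)$ exactly when $\eta$ is critical at $\pi(y)$. The Koszul complex $\K'$ of $\theta'$ maps to $\K$, and $u$ is the image of the section of $R^0\hat h_*\K'$ defined by $\ell$. As $\K'$ is exact where $\theta'\neq0$ and $\hat h$ is proper, $u$ is supported on $\hat h(\{\theta'=0\})$.

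(2) Let $\eta$ be critical at $x$ and choose $y\in\pi^{-1}(x)$. Since $\theta(y,\eta)=0$, evaluation of the last term at $(y,\eta)$ is a morphism of complexes from $\K$ to a skyscraper sheaf of length one. It induces a homomorphism from $R^0\hat h_*\K$ to a skyscraper sheaf at $\eta$, which sends $u$ to $u(y)\neq0$. Hence $\eta\in\Ch(u)$.

(3) If the zero set of $t\circ f$ lies in $E$, then the restriction of $h$ to $Y\setminus G$ factors through the affine open immersion of $\{t\neq0\}$. So $\N$ is the direct image of its restriction to this open set, and $t$ acts bijectively.

If $E=0$, the Hodge module is pure, and $(\N,F)$ decomposes according to strict supports \cite[Thm. 5.3.1]{S1}. The sheaf $F_0\N=h_*\omega_Y$ has no nonzero local section supported on a proper closed subset of $f(X)$. It is therefore contained in the summand with strict support $f(X)$. We replace $\N$ by this summand, which does not change $\Ch(u)$. The sections killed by a power of $t$ now form a $\DD$-submodule with smaller support, so they are zero.
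\end{proof}

We call a point $x\in X$ \emph{free} if, after replacing the base by a neighborhood of $f(x)$, some positive power of $\omega_X(E)$ has a section which does not vanish at $x$. Thus $K_X+E$ is $f$-semiample if and only if all points are free.

\section{Proof of Theorem \ref{thm:main}}
In this section $E=0$. We start by recalling a result of Teissier (\cite[Ch. V, \S1.2]{T2}, see also \cite[Part I, \S1.8]{GM}), which says that complex Whitney stratifications have nondegenerate covectors at every point.

\begin{thm}\label{thm:teissier}
Let $S\subset\overline{S'}$ be distinct strata of a Whitney stratification of a closed subvariety of a smooth complex variety $B$. For every $b\in S$, the fiber over $b$ of the closure of the conormal bundle $T^*_{S'}B$ is a proper closed subset of $(T^*_SB)_b$.
\end{thm}

Theorem \ref{thm:main} is a special case of the following statement.

\begin{thm}\label{thm:point}
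Let $f:X\to Z$ be projective and surjective, with $X$ smooth, and take a Whitney stratification of $Z$ such that $f$ is smooth over the open stratum. If $x$ is a free point and $f(x)$ lies on the stratum $S$, then $T_{f(x)}S\subset df_x(T_xX)$.
\end{thm}
\begin{proof}
After shrinking $Z$ around $f(x)$, we may assume that it is closed in a smooth affine variety $B$, and that $X$ has a pluricanonical form $\sigma$ with $\sigma(x)\neq0$. Let $u$ be given by Proposition \ref{prop:root}. By part (2) of that proposition, it suffices to show that
\begin{equation}\label{eq:goal}
\Ch(u)_b\subset(T^*_SB)_b\quad\textrm{for every stratum $S$ and every }b\in S.
\end{equation}
We use descending induction on $\dim S$. For the open stratum, (\ref{eq:goal}) follows from Proposition \ref{prop:root}(1), because $f$ is smooth over it.

Let $S$ be another stratum and $b\in S$. After shrinking $B$ around $b$, all the remaining strata contain $S$ in their closure. They have larger dimension, and the open stratum is one of them. Set
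$$\Lambda:=\bigcup_{S'\neq S}\overline{T^*_{S'}B}.$$
By Theorem \ref{thm:teissier}, $\Lambda_b$ is a proper subset of the vector space $(T^*_SB)_b$. We can thus find a function $t$ near $b$ which vanishes on $S$ and satisfies $dt(b)\notin\Lambda_b$. In particular $dt(b)\neq0$, and we shrink $B$ so that $dt$ vanishes nowhere. The function $t$ does not vanish identically on $Z$, since otherwise $dt$ would be conormal to the open stratum. Hence $t$ acts injectively on $\N$.

By induction, $\Ch(u)$ is contained in $\Lambda$ over $\{t\neq0\}$. Lemma \ref{lem:key} implies that any $\eta\in\Ch(u)_b$ is a limit
$$\eta=\lim_{i\to\infty}\big(\lambda_i+\tau_i\,dt(b_i)\big),\qquad b_i\to b,\quad\lambda_i\in\Lambda_{b_i},\quad\tau_i\in\CC.$$
The sequence $\tau_i$ is bounded. Otherwise, along a subsequence, the covectors $-\lambda_i/\tau_i\in\Lambda$ would converge to $dt(b)$. So we may assume that $\tau_i$ converges, and we conclude that
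$$\eta\in\Lambda_b+\CC\,dt(b)\subset(T^*_SB)_b.$$
\end{proof}

\begin{rem}\label{rem:pure}
If $f$ is minimal and $Z$ is smooth, the same argument shows that $\Delta$ has no component of codimension at least $2$. Indeed, let $b$ be a general point of such a component, let $x\in f^{-1}(b)$, and construct $u$ as above with $B=Z$. Near $b$ there are two functions $t_1,t_2$ which vanish on $\Delta$ and have independent differentials. Over $Z\setminus\Delta$ the cone $\Ch(u)$ lies in the zero section, so Lemma \ref{lem:key} gives
$$\Ch(u)_b\subset\CC\,dt_1(b)\cap\CC\,dt_2(b)=0.$$
Hence $f$ is smooth at every point over $b$, a contradiction.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:top}]
Over the open stratum, (1) and (2) follow from Ehresmann's Theorem. Let $b$ be a point of another stratum $S$. Embed $Z$ locally in a manifold with holomorphic coordinates $(z,w)$ centered at $b$, in which $S=\{w=0\}$, and put $r:=|w|^2$. By the Whitney conditions, near $b$ the map $z$ is a submersion on every stratum, and $(z,r)$ is a submersion on every stratum other than $S$ (cf. \cite[Lemma 7.3]{Ma}). Theorem \ref{thm:main} then implies that, near $f^{-1}(b)$, the map $z\circ f$ is a submersion and $(z,r)\circ f$ is a submersion outside $f^{-1}(S)$.

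For small $\delta,\varepsilon>0$, let $U\subset S$ be the ball $|z|<\delta$ and set
$$W:=f^{-1}\{|z|<\delta,\ r\leq\varepsilon\},\qquad q:=z\circ f:W\to U.$$
The map $q$ is proper, and it is a submersion on $W$ and on its boundary. It is thus a fiber bundle. We claim that for each $c\in U$ the inclusion $f^{-1}(c)\subset q^{-1}(c)$ is a homotopy equivalence.

On $q^{-1}(c)$ the function $r\circ f$ has no critical value in $(0,\varepsilon]$. So its sublevel sets $W_{\varepsilon'}$, for $0<\varepsilon'\leq\varepsilon$, are deformation retracts of $q^{-1}(c)$, and they form a basis of neighborhoods of $f^{-1}(c)$. The compact analytic set $f^{-1}(c)$ is also a deformation retract of some neighborhood $A$ in $q^{-1}(c)$. For small $\varepsilon'$ we get inclusions
$$f^{-1}(c)\subset W_{\varepsilon'}\subset A\subset q^{-1}(c),$$
in which the composition of any two consecutive maps is a homotopy equivalence. Hence all three are homotopy equivalences. This proves the claim and, since $S$ is connected, it proves (1).

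By the claim and proper base change, the restriction map $R^iq_*\mathbb L\to(R^if_*\mathbb L)\vert_U$ is an isomorphism, which gives (2). Finally, by (2) every direct summand of $Rf_*\QQ$ has locally constant cohomology sheaves on the strata. If its support is irreducible, it is the closure of a stratum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sim}]
As $f$ is birational, $K_X$ is $f$-semiample by the relative Base Point Free Theorem \cite[Thm. 3.24]{KM}. Over the smooth locus of $Z$, the divisor $K_X-f^*K_Z$ is effective, exceptional and $f$-nef. It is zero by the Negativity Lemma \cite[Lemma 3.39]{KM}, so $f$ is an isomorphism there. Theorem \ref{thm:main} therefore applies, and it shows that $p\circ f$ is a submersion.

Fix $c\in T$. It remains to see that each connected component of the smooth fiber $X_c$ meets the preimage of the open stratum. The morphism from $X$ to the normalization $Z^\nu$ has connected fibers. So the image of a connected component of $X_c$ is open and closed in the fiber of $Z^\nu$ over $c$, and has dimension at least $\dim Z-\dim T$. The strata which are not open meet $p^{-1}(c)$ in smaller dimension.
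\end{proof}

\begin{rem}
A resolution as in Corollary \ref{cor:sim} need not exist. However, every quasi-projective $Z$ has a relative minimal model $X'\to Z$ with terminal singularities \cite{BCHM}. As above, it is an isomorphism over the smooth locus of $Z$, and $K_{X'}$ is relatively semiample. Choose a resolution $X\to X'$ which is an isomorphism over the smooth locus of $X'$. The points of this locus are free, so Theorem \ref{thm:point} shows that $X'\to T$ is smooth at every smooth point of $X'$. We make no claim about the singular points of $X'$.
\end{rem}

\section{Proof of Theorem \ref{thm:log}}
We keep all the hypotheses of Theorem \ref{thm:log} except the semiampleness of $K_X+E$, and we prove the conclusion at every free point. The smoothness hypothesis means that no nonzero covector over $B\setminus D$ is critical at a point of $X$. We first treat forms without poles.

\begin{lem}\label{lem:strata}
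If $\eta\in T^*_bB$ is critical at a free point $x$, then its image in the fiber of $\Omega^1_B(\log D)$ at $b$ is zero.
\end{lem}
\begin{proof}
After shrinking $B$, we have \'etale coordinates $t_1,\ldots,t_r,z_1,\ldots,z_k$ vanishing at $b$, with $D=\{t_1\cdots t_r=0\}$, and a section $\sigma$ of a power of $\omega_X(E)$ with $\sigma(x)\neq0$. Let $\N$ and $u$ be given by Proposition \ref{prop:root}. Since $f^{-1}(D)\subset E$, each $t_i$ acts injectively on $\N$.

Let $\Lambda\subset T^*B$ be the subbundle spanned by $dt_1,\ldots,dt_r$, and set $B_i:=\{t_{i+1}\cdots t_r\neq0\}$. Over $B_0=B\setminus D$, the cone $\Ch(u)$ is contained in the zero section, hence in $\Lambda$. If it is contained in $\Lambda$ over $B_{i-1}$, the same holds over $B_i$, by Lemma \ref{lem:key} applied to $t_i$. Thus $\Ch(u)\subset\Lambda$ over $B_r=B$. It follows that $\eta$ is a combination of the forms $dt_i=t_i\,(dt_i/t_i)$, which vanish at $b$ as logarithmic forms.
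\end{proof}

To remove the poles we blow up. Given a smooth variety with a simple normal crossing divisor, we call \emph{admissible} a sequence of blow-ups, each centered at the intersection of two components of the reduced total transform of the divisor. After an admissible sequence, the total transform has simple normal crossings, and the bundle of logarithmic $1$-forms is the pull-back of the original one. Moreover, given finitely many effective divisors supported on the original divisor, some admissible sequence makes the sum of their ideals invertible \cite{Go}.

\begin{proof}[Proof of Theorem \ref{thm:log}]
Let $x$ be a free point, and choose coordinates around $b=f(x)$ as in the previous proof. Suppose that the conclusion fails at $x$. Then there is a form
$$\xi=\sum_i s_i\frac{dt_i}{t_i}+\sum_j c_j\,dz_j,$$
with constant coefficients not all zero, such that $f^*\xi$ vanishes at $x$ as a section of $\Omega^1_X(\log E)$. Note that $\xi$ vanishes nowhere as a section of $\Omega^1_B(\log D)$.

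Taking residues, we find
$$\sum_i s_i\,\mathrm{ord}_{E'}(f^*t_i)=0$$
for every component $E'$ of $E$ through $x$. This linear system has integer coefficients, so $(s_i)$ is a complex linear combination of integer solutions. Each integer solution $(m_i)$ defines a Laurent monomial $\prod t_i^{m_i}$, whose pull-back to $X$ is a unit at $x$. We can therefore write
\begin{equation}\label{eq:xi}
\xi=\sum_l\lambda_l\frac{dw_l}{w_l}+\sum_j c_j\,dz_j,
\end{equation}
where the $w_l$ are Laurent monomials in the $t_i$ and each $f^*w_l$ is a unit at $x$.

Choose an admissible sequence $(\tilde B,\tilde D)\to(B,D)$ after which every $w_l$ is a morphism to $\mathbb P^1$. The ideal of the first center pulls back to the sum of the ideals of two divisors supported on $E$. Making it invertible, and repeating this for the other centers, we obtain an admissible sequence $(\tilde X,\tilde E)\to(X,E)$ such that $f$ lifts to $\tilde f:\tilde X\to\tilde B$. The bundles of logarithmic forms on $\tilde X$ and $\tilde B$ are pull-backs. Hence $\tilde f$ satisfies our hypotheses, any point $\tilde x$ over $x$ is free, and $\tilde f^*\xi$ vanishes at $\tilde x$.

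Let $\tilde b:=\tilde f(\tilde x)$. The value of $w_l$ at $\tilde b$ equals that of $f^*w_l$ at $x$, so it lies in $\CC^*$. By (\ref{eq:xi}), $\xi$ is a regular $1$-form near $\tilde b$, and its value there is critical at $\tilde x$. Lemma \ref{lem:strata} says that $\xi$ vanishes at $\tilde b$ as a section of $\Omega^1_{\tilde B}(\log\tilde D)$. This is impossible, because it is the pull-back of a nowhere vanishing section.
\end{proof}

\begin{rem}
Semiampleness cannot be dropped from Theorems \ref{thm:main} and \ref{thm:log}. Let $f$ be the blow-up of the origin of $\mathbb A^2$, followed by $(x,y)\mapsto(x^2,y)$. The discriminant is a line $D$, and its reduced preimage $E$ has simple normal crossings. In one chart $f(x,v)=(x^2,xv)$. Thus $df=0$ at the origin, and $f^*dy$ vanishes there also as a logarithmic form.
\end{rem}

\section{Proof of Theorem \ref{thm:petri}}
The statement is local in the \'etale topology. We thus consider a family of curves $\mathcal C\to B$ with a section $P$, where $B$ is irreducible and \'etale over $\M_g$. Let $f:\G\to B$ be the relative variety of pencils of degree $d$. We need the following facts, for which we refer to \cite[Ch. XXI]{ACG}.

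The scheme $\G$ is smooth of dimension $2d+2g-5$, and at a point $(C,L,V)$ the annihilator of the image of $df$ is the image of $\mu_{1,V}$. Pencils which have base points or are not simply branched depend on fewer parameters. As the Hurwitz space is irreducible and dominates $\M_g$ for $d\geq(g+2)/2$, every component of $\G$ maps onto $B$.

The map $\mu_{1,V}$ is explicit. Let $s$ be an equation of the base divisor $\Phi$ of $V$, let $A:=L(-\Phi)$, and write $V=\langle sa_1,sa_2\rangle$. By the Base Point Free Pencil Trick, the elements of $\ker\mu_{0,V}$ are the tensors $sa_1\otimes\gamma a_2-sa_2\otimes\gamma a_1$ with $\gamma\in H^0(C,K_C\otimes A^{-2}(-\Phi))$. The image of such a tensor under $\mu_{1,V}$ is
\begin{equation}\label{eq:gauss}
s\,\gamma\,(a_2\,da_1-a_1\,da_2).
\end{equation}
In particular $\mu_{1,V}$ is injective, and the preimage of $\widetilde{GP}^1_{g,d}$ in $B$ is the union of the discriminants of the components of $\G$.

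\begin{lem}\label{lem:can}
If $d\leq g-1$, then $\omega_\G$ is $f$-semiample.
\end{lem}
\begin{proof}
Let $J\to B$ be the relative Picard variety of degree $d$, and let $\mathcal L$ be the Poincar\'e bundle which is trivial along $P$. For $k\gg0$, let $\mathcal E$ and $\mathcal F$ be the direct images on $J$ of $\mathcal L(kP)$ and $\mathcal L(kP)\vert_{kP}$. They have ranks $k+d-g+1$ and $k$, and $\det\mathcal F$ is a pull-back from $B$. Let $\mathcal U$ be the tautological subbundle on the Grassmann bundle $\mathrm{Gr}(2,\mathcal E)$. Then $\G$ is the zero scheme of the natural map $\mathcal U\to\mathcal F$, and it has the expected codimension $2k$. By adjunction, up to a line bundle coming from $B$,
\begin{equation}\label{eq:can}
\omega_\G\simeq(\det\mathcal U^\vee)^{\otimes(g-1-d)}\otimes(\det\mathcal E^\vee)^{\otimes2}.
\end{equation}
The bundle $\mathcal E^\vee$ is ample on the fibers of $J\to B$ (cf. \cite[Ch. VII, \S2]{ACGH}). Hence $\det\mathcal E^\vee$ is ample on $J$ relative to $B$. By the Pl\"ucker embedding, $\det\mathcal U^\vee$ is ample on $\mathrm{Gr}(2,\mathcal E)$ relative to $B$. The lemma follows from (\ref{eq:can}).
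\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:petri}]
By Lemma \ref{lem:can}, each component of $\G$ is minimal over $B$. The locus $\widetilde{GP}^1_{g,d}$, which is nonempty by \cite{F}, has pure codimension $1$ by Remark \ref{rem:pure}. Adding its complement to a Whitney stratification of it, we get a Whitney stratification of $B$. Theorem \ref{thm:main} then gives the second assertion.

Let $[C]$ be a smooth point of the divisor. The images of all the injective maps $\mu_{1,V}$ lie in the conormal line, which is spanned by a quadratic differential $\varphi$. So $\dim\ker\mu_{0,V}\leq1$ for every pencil. If equality holds, (\ref{eq:gauss}) shows that $\Phi+R\leq\mathrm{div}(\varphi)$, where $R$ is the ramification divisor of $\langle a_1,a_2\rangle$. This leaves finitely many choices for $\Phi$ and $R$, and also for $A$, since $A^2\simeq K_C^{-1}(R)$. Finally, the map sending a pencil in $H^0(C,A)$ to the divisor of its Wronskian is finite, because it is a morphism on a Grassmannian defined by a subsystem of the Pl\"ucker system. Hence there are finitely many choices for $V$.
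\end{proof}

\begin{rem}
The bound $d\leq g-1$ is needed. For $g=d=4$, the Petri map of a pencil can have a kernel only if $K_C\otimes L^{-1}$ is a $g^1_2$. On a hyperelliptic curve it does have one, for the pencils with base points inside $\vert2g^1_2\vert$. Thus $\widetilde{GP}^1_{4,4}$ is the hyperelliptic locus, which has codimension $2$. The pencils inside $\vert2g^1_2\vert$ form a plane, on which $\omega_\G$ restricts to $\OO(-1)$ by (\ref{eq:can}). Our argument is limited to pencils because the universal family of linear series of higher dimension may be singular.
\end{rem}

\end{document}
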